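\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem-x}{Theorem}
\newtheorem*{concl-x}{Conclusion}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{obs}[theorem]{Observation}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{concl}[theorem]{Conclusion}
\newtheorem{qst}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{conv}[theorem]{Convention}
\newtheorem{cont}[theorem]{Context}
\newtheorem{disc}[theorem]{Discussion}

\newcommand{\C}{\mathfrak{C}}
\newcommand{\U}{\mathfrak{U}}
\newcommand{\de}{\mathcal{D}}
\newcommand{\vp}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}

\title[Existence of simple covers]{Existence of simple covers and the continuous complexity of simple theories}
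\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A hyperimaginary sort of a first order theory is a structure in the sense of continuous logic. We ask which continuous theories arise in this way from simple theories. Call the sort transparent if each of its small subsets can be named by real parameters which induce no further structure on it. We prove that a continuous theory is a transparent hyperimaginary sort of a simple first order theory if and only if it is simple and dictionaric in the sense of Hanson. The second condition is needed for any first order theory, so simplicity of the ambient theory imposes only simplicity of the sort. In particular every $\omega$-stable continuous theory occurs. The construction preserves forking, each property $NSOP_n$ for $n\geq 3$, and, above the dividing line at lowness, position in Keisler's order.
\end{abstract}

\maketitle

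\section{Introduction}

\subsection{Background}
In their work on ultrapowers of simple theories, Malliaris and Shelah \cite{MS} stress how little is known about the distance between an arbitrary simple theory and the familiar examples. They locate one source of complexity in amalgamation. A second is the additional forking in non-low theories, which is the reason for the large cardinal in their main theorem. The present paper is about a third, the structure carried by hyperimaginaries, that is, by classes of type-definable equivalence relations.

Canonical bases in simple theories are hyperimaginaries \cite{HKP}, so these objects cannot be avoided. They reduce to ordinary imaginaries in stable theories, by Pillay and Poizat \cite{PP}, and in supersimple theories, by Buechler, Pillay and Wagner \cite{BPW}. Buechler \cite{Bu} and Shami \cite{Sha} eliminated the bounded ones in low theories. These theorems suggested that simplicity might force every hyperimaginary sort to be essentially discrete. Casanovas and Wagner \cite{CW}, and later Conant \cite{Co}, found genuinely metric quotients in theories without the strict order property, but their examples are not simple. A related expectation, the stable forking conjecture, was recently refuted by Freitag and Mutchnik \cite{FM}.

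Continuous logic, by contrast, has many stable theories which are not at all discrete. Hilbert spaces, probability algebras and $L^p$ lattices are examples \cite{BBHU}, and Hanson \cite{H2} has given a strictly simple one. The obvious way to make such a structure first order is to name conditions like $\vp(x,y)\leq\frac12$. This typically defines a linear order. So the question is which continuous theories can be presented in first order logic without losing their place in classification theory.

\subsection{Results}
A \emph{cover} of a continuous theory $T_0$ is a first order theory $T$ together with a presentation of the monster model of $T_0$ as a quotient of that of $T$. It is \emph{transparent} if every small subset of the quotient can be lifted without inducing any structure beyond that of $T_0$. Following Hanson \cite{H1}, $T_0$ is \emph{dictionaric} if a definable set can be inserted between any closed set and any open set containing it. Precise definitions are in \S\ref{s:defs}. All languages are countable, and all results are in ZFC.

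\begin{theorem-x}[Characterization of transparent sorts, Theorem \ref{t:main} below]
A complete continuous theory $T_0$ has a transparent cover if and only if it is dictionaric. It has a simple transparent cover if and only if it is dictionaric and simple.
\end{theorem-x}

One construction serves for all dictionaric $T_0$. It gives a theory $T$ with quantifier elimination, in a language of relations and unary functions. Write $\theta$ for the quotient map and $\gen{A}$ for the substructure generated by $A$.

\begin{theorem-x}[Preservation, Theorems \ref{t:simple} and \ref{t:nsop} below]
If $T_0$ is simple then so is $T$. In that case $A$ and $B$ are independent over $C$ exactly when $\gen A\cap\gen B\subseteq\gen C$ and $\theta\gen A$, $\theta\gen B$ are independent over $\theta\gen C$ in the sense of $T_0$. For each $n\geq 3$, $T$ is $NSOP_n$ if and only if $T_0$ is.
\end{theorem-x}

\begin{concl-x}[Conclusion \ref{c:wstable} below]
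Every $\omega$-stable continuous theory is, with its own forking relation, a transparent hyperimaginary sort of a simple first order theory.
\end{concl-x}

We also compute the effect on saturation of ultrapowers. Keisler \cite{K} extended his order to continuous theories, which raises the question of whether new classes appear.

\begin{theorem-x}[On Keisler's order, Theorem \ref{t:ultra} and Conclusion \ref{c:keisler} below]
A regular ultrafilter which is flexible and good for the random graph is good for $T$ if and only if it is good for $T_0$. Hence every dictionaric continuous theory which lies above some non-low first order theory is Keisler-equivalent to a first order theory.
\end{theorem-x}

Two limits should be stated. We do not decide whether a simple theory which is not dictionaric must have a simple cover that induces additional structure. We also do not remove the supercompact cardinal from the main theorem of \cite{MS}.

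\section{Overview and preparation}

\subsection{Overview}
Each element $a$ of the cover has a \emph{position} $\theta a$ in a model of $T_0$. The language records \emph{readings}, which are rounded values of continuous formulas at these positions. Wherever several roundings are accurate enough, the choice among them is generic, in the spirit of \cite{CP}.

This alone does not work. Whether some $x$ has prescribed readings against a tuple $\bar a$ is then a sharp inequality on $\theta\bar a$, so the order reappears after one quantifier.

To blur these inequalities we give each element countably many \emph{pointers}. Its readings against the elements it points to are allowed a little extra error, which tends to zero with the index of the pointer. Any finite configuration around $x$ can then be imitated by an element which points to all the parameters involved. We are free to legislate when such an element exists, and we do so by a quantifier-free condition on the parameters, called a \emph{licence}. This gives quantifier elimination.

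Licences constrain only the substructure generated by a single element, so they never obstruct amalgamation. This gives the preservation theorems. The device of permitting a finite but growing number of exceptions recalls Casanovas's non-low simple theory \cite{Ca}.

\subsection{Why definable sets?}
The formula defining a licence cannot separate points of a closed set from points just outside it. So an element must be movable, by a small distance, to a position where its constraints hold with room to spare. Definability of a set says essentially that such moves are possible. We use it once, in Lemma \ref{l:local}.

\subsection{Structure of the paper}
In \S\ref{s:valid} we define the class of valid structures, and in \S\ref{s:qe} we prove that it has a model completion. In \S\ref{s:forking} we compute forking. The characterization is in \S\ref{s:main}, and the results on ultrapowers are in \S\ref{s:ultra}. We end with questions in \S\ref{s:q}.

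\subsection{Basic definitions}\label{s:defs}

\begin{conv}
$T_0$ is a complete continuous theory in a countable, one-sorted, relational language, with metric $d$, and $\U$ is a sufficiently saturated model. A \emph{formula} of $T_0$ is a definable predicate, that is, a continuous real function on a type space. The words \emph{open} and \emph{closed} refer to the logic topology. We identify a set of types with its set of realizations. A closed set $X$ is \emph{definable over $B$} if it is empty or $\dist(x,X)$ is a formula over $B$. See \cite{BBHU} for background.
\end{conv}

\begin{defn}[after Hanson \cite{H1}]
$T_0$ is \emph{dictionaric} if whenever $\bar v$ is a finite tuple from $\U$ and $K\subseteq U\subseteq S_1(\bar v)$, with $K$ closed and $U$ open, there is a set $X$ definable over $\bar v$ with $K\subseteq X\subseteq U$.
\end{defn}

Hanson asks this of all type spaces over all parameter sets. The proof of Theorem \ref{t:main} will show that the stated case implies the case of finitely many variables over any small set.

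\begin{defn}
A \emph{cover} of $T_0$ is a complete countable first order theory $T$, with monster model $\C$, and a surjection $\theta:\C\to\U$ such that for each formula $\vp$ of $T_0$ the value $\vp(\theta\bar a)$ is a continuous function of $\tp(\bar a)$.

The cover is \emph{transparent} if every small $B\subseteq\U$ equals $\theta(A)$ for some small $A\subseteq\C$ with the following property: any two finite tuples from $\U$ with the same $T_0$-type over $B$ are conjugate under $\operatorname{Aut}(\C/A)$.
\end{defn}

Thus $\U$ is the quotient of $\C$ by the type-definable equivalence relation $d(\theta x,\theta y)=0$. The case $B=\emptyset$ of transparency says that the induced structure on $\U$ is exactly that of $T_0$.

\begin{fact}[Kim and Pillay \cite{KP}]\label{f:kp}
Suppose a first order theory has a ternary relation on small sets satisfying invariance, symmetry, full transitivity, finite character, local character, extension, and the independence theorem over models. Then the theory is simple, and the relation is nonforking.
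\end{fact}

\begin{fact}[Ben Yaacov \cite{BY1,BY2}]\label{f:by}
If $T_0$ is simple, then nonforking in $\U$ has the properties listed in \ref{f:kp}, for tuples of any small length. If $T_0$ is not simple, there are a formula $\vp(\bar x,\bar y)\geq0$, $\ep>0$, $k<\omega$ and parameters $\bar v_\eta$, $\eta\in{}^{\omega>}\omega$, such that the conditions $\vp(\bar x,\bar v_\eta)=0$ are consistent along each branch, and the conditions $\vp(\bar x,\bar v_{\eta^\frown j})\leq\ep$, $j<\omega$, are $k$-inconsistent for each $\eta$.
\end{fact}

For $n\geq3$ we use the usual reformulation of $NSOP_n$, which applies in both logics (see \cite{CT}). A theory is $NSOP_n$ if for every indiscernible sequence $\langle\bar a_j:j<\omega\rangle$ of possibly infinite tuples, with $p=\tp(\bar a_0,\bar a_1)$, the type
\[ p(\bar x_0,\bar x_1)\cup p(\bar x_1,\bar x_2)\cup\dots\cup p(\bar x_{n-1},\bar x_0) \]
is consistent.

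\section{Definition of ``valid structure''}\label{s:valid}

\begin{cont}\label{cont}
In \S\S\ref{s:valid}--\ref{s:forking}, $T_0$ is dictionaric, and we fix the following.
\begin{enumerate}
\item A list $\langle\vp_i:i<\omega\rangle$ of $[0,1]$-valued formulas, $\vp_i$ of arity $n_i\geq1$. For each $n\geq 1$, every tail of the list is uniformly dense in the $[0,1]$-valued formulas of arity $n$.
\item $\ep_i=2^{-i}$, and the finite set $D_i$ of multiples of $\ep_i$ in $[0,1]$.
\item Numbers $\eta_k>0$ such that for $i<k$, moving each argument of $\vp_i$ by at most $\eta_k$ changes its value by at most $2^{-3k}$.
\end{enumerate}
\end{cont}

We begin with the part of the structure which makes no use of definable sets.

\begin{defn}\label{d:positioned}
A \emph{positioned set} is a set $A$ with functions $f_m:A\to A$ for $m<\omega$, \emph{readings} $r_i:A^{n_i}\to D_i$ for $i<\omega$, and a map $\theta:A\to\U$, satisfying (P1) and (P2) below.

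Let $I(a)=\{m:f_m(a)\neq a\}$. Say $a$ \emph{points to} $b$ if $b=f_m(a)$ for some $m\in I(a)$. An \emph{apex} of a tuple is an entry $a$ which points to all entries different from $a$. The \emph{height} of the tuple is then the least $h$ such that all those entries lie in $\{f_m(a):m<h\}$.
\begin{enumerate}
\item[(P1)] The relation ``points to'' has no directed cycles, and $m\mapsto f_m(a)$ is injective on $I(a)$. So a tuple has at most one apex.
\item[(P2)] The error $|r_i(\bar a)-\vp_i(\theta\bar a)|$ is at most $\ep_i(1+2^{-h})$ if $\bar a$ has an apex and height $h$. Otherwise it is at most $\ep_i$.
\end{enumerate}
A value in $D_i$ is \emph{accurate} for a tuple if its error is at most $\ep_i$. Accurate values always exist.
\end{defn}

All errors are at most $2\ep_i$. So by \ref{cont}(1), the readings on $\bar a$ determine the type of $\theta\bar a$, continuously. We need the following finite version of this.

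\begin{obs}\label{o:licence}
Let $F\subseteq O\subseteq S_{\bar y}(\emptyset)$, with $F$ closed, $O$ open and $\bar y$ finite. There is a condition $\Lambda(\bar y)$ on finitely many readings of tuples from $\bar y$ such that in every positioned set,
\[ \theta\bar a\in F\ \implies\ \Lambda(\bar a)\ \implies\ \theta\bar a\in O. \]
\end{obs}

\begin{proof}
Two types which give values within $4\ep_i$ of each other to all instances of all the $\vp_i$ are equal. By compactness there is $N$ such that no type in $F$ is related in this way, for the indices $i<N$, to a type outside $O$. Let $\Lambda$ say that the readings of index $i<N$ are within $2\ep_i$ of the values at some one type in $F$.
\end{proof}

Next we put dictionaricity into a form which is uniform in the parameters.

\begin{lemma}\label{l:local}
Let $K\subseteq U\subseteq S_{x\bar y}(\emptyset)$, with $K$ closed, $U$ open and $\bar y$ finite, and let $\eta>0$. There is a finite set of triples $(\psi,F,O)$, where $\psi(x,\bar y)\geq0$ is a formula and $F\subseteq O\subseteq S_{\bar y}(\emptyset)$ are respectively closed and open, such that:
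\begin{enumerate}
\item[(a)] if $(u,\bar v)\in K$, then for some triple, $\bar v\in F$ and $\psi(u,\bar v)=0$;
\item[(b)] for each triple, if $\bar v\in O$ and $\psi(u,\bar v)\leq1$, then $(u,\bar v)\in U$, and there is $u'$ with $d(u,u')\leq\eta$ and $\psi(u',\bar v)=0$;
\item[(c)] for each triple, if $\bar v\in O$ then there is $u$ with $\psi(u,\bar v)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q$ lie in the projection of $K$ to $S_{\bar y}(\emptyset)$, and let $\bar w$ realize $q$. Choose $X$ definable over $\bar w$ between the fibers $K_{\bar w}$ and $U_{\bar w}$. It is nonempty. By Tietze's theorem there is a formula $\delta(x,\bar y)\geq 0$ with $\delta(x,\bar w)=\dist(x,X)$. By compactness there is a positive $\ep\leq\eta/3$ such that $\delta(u,\bar w)\leq2\ep$ implies $u\in U_{\bar w}$.

Let $O$ be the set of types of tuples $\bar v$ such that:
\begin{enumerate}
\item[(i)] $\inf_x\delta(x,\bar v)<\ep$;
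\item[(ii)] $\delta(u,\bar v)<\ep$ whenever $(u,\bar v)\in K$;
\item[(iii)] whenever $\delta(u,\bar v)\leq2\ep$, we have $(u,\bar v)\in U$ and
\[ \inf_{x}\max\{\tfrac13d(u,x),\ \delta(x,\bar v)\}<\ep. \]
\end{enumerate}
Condition (i) is open. The failure of each of (ii) and (iii) is the projection of a closed set, so these are open too. All three hold at $q$.

Let $F\subseteq O$ be a closed neighborhood of $q$, and let $\psi=\max\{\delta-\ep,0\}/\ep$. Then (iii) gives (b) and (i) gives (c). Finitely many of the sets $F$ cover the projection of $K$, and for these (ii) gives (a).
\end{proof}

Each element will carry a record of choices of such triples, one for each finite approximation to its relations with its pointers.

\begin{defn}[Frames and places]
A \emph{frame} is a pair $s=(l,J)$ with $l<\omega$ and $J\subseteq l=\{0,\dots,l-1\}$. Its \emph{level} is $l$, and its variables are $x$ and $\bar y_J=\langle y_m:m\in J\rangle$. Put $(l,J)\leq(l',J')$ if $l\leq l'$ and $J\subseteq J'$.

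Enumerate the frames in order type $\omega$, first by level and then by $|J|$. If $s$ is the $n$th frame, let
\[ t_s=1-2^{-n},\qquad t_s^+=1-2^{-n-1}. \]
So $0\leq t_s<t_s^+\leq t_{s'}<1$ whenever $s'$ is listed after $s$.

A \emph{place} is a pair $(i,\bar z)$, where $\bar z$ is an $n_i$-tuple of variables from $x,y_0,y_1,\dots$ in which $x$ occurs. Let $J=\{m:y_m\text{ occurs in }\bar z\}$. The \emph{height} of the place is the least $h$ with $J\subseteq h$. Its \emph{frame} is $(\max\{i+1,h\},J)$, and its \emph{level} is the level of this frame. Each frame has finitely many places.
\end{defn}

\begin{defn}[Labels and charts]\label{d:labels}
By recursion on the frame $s=(l,J)$ we define a finite set of \emph{labels at $s$}. Each label $\ell$ comes with a formula $\psi_\ell(x,\bar y_J)$.

Let $\tau$ choose a label at each frame $s'<s$. Let $c$ assign a value in $D_i$ to each place $(i,\bar z)$ with frame $s$. Writing $h$ for the height of the place, let $K$ be the closed set defined by all the conditions
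\[ \psi_{\tau(s')}\leq t_s,\qquad |c(i,\bar z)-\vp_i(\bar z)|\leq\ep_i(1+2^{-h-1}), \]
and let $U\supseteq K$ be the open set defined by all the conditions
\[ \psi_{\tau(s')}<t^+_s,\qquad |c(i,\bar z)-\vp_i(\bar z)|<\ep_i(1+2^{-h}). \]
Apply Lemma \ref{l:local} to $K$, $U$ and $\eta_l$. For each resulting triple, $\ell=(\tau,c,\psi,F,O)$ is a label at $s$, with $\psi_\ell=\psi$. Its \emph{licence} is the condition $\Lambda(\bar y_J)$ given by \ref{o:licence} for $F\subseteq O$.

A \emph{chart} on a downward closed set of frames is a choice of a label at each of them, such that the component $\tau$ of each chosen label lists the labels chosen below it. Through the components $c$, a chart \emph{prescribes} a value at each place of its frames.
\end{defn}

\begin{defn}[Valid structures]\label{d:valid}
The language $L$ has the function symbols $f_m$, a relation ``$r_i(\bar x)=v$'' for each $i$ and $v\in D_i$, and a unary predicate for each label. An $L$-structure $A$, possibly empty, is \emph{valid} if some map $\theta$ makes it a positioned set in which every $a\in A$ satisfies:
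\begin{enumerate}
\item[(V1)] $a$ has exactly one label at each frame $(l,J)$ with $J\subseteq I(a)$, and none at other frames. These labels form a chart, which prescribes the actual readings under the substitution $x\mapsto a$, $y_m\mapsto f_m(a)$.
\item[(V2)] For each label $\ell$ of $a$, its licence holds of $\bar a=\langle f_m(a):m\in J\rangle$, and $\psi_\ell(\theta a,\theta\bar a)\leq1$.
\end{enumerate}
We call such a $\theta$ a \emph{position map} for $A$.
\end{defn}

Whether a map is a position map for $A$ depends only on the $T_0$-type of its image, enumerated by $A$. By the remark before \ref{o:licence}, that type is unique.

\begin{obs}
The valid structures are the models of a universal $L$-theory.
\end{obs}

\begin{proof}
The class is closed under isomorphism and substructures, so it suffices to check ultraproducts. Take positions in the metric ultraproduct. Every requirement passes directly, except (P2) for a tuple with no apex. For each $h$, almost every coordinate of such a tuple either has no apex or has height at least $h$. So its error is at most $\ep_i(1+2^{-h})$ for every $h$.
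\end{proof}

There are two ways of building valid structures.

\begin{lemma}[Free unions]\label{l:union}
Let $A_j$, $j<n$, be valid structures, any two of which intersect in a common substructure. Let $\theta:\bigcup_jA_j\to\U$ restrict to a position map on each. Give arbitrary accurate readings to the tuples contained in no $A_j$. Then the union is valid, with position map $\theta$.
\end{lemma}

\begin{proof}
Everything reachable by pointers from an element of $A_j$ lies in $A_j$. So (P1), (V1) and (V2) are inherited, and (P2) holds by the choice of readings.
\end{proof}

\begin{lemma}[Adding a point]\label{l:point}
Let $A$ be valid with position map $\theta$. Let $\bar a=\langle a_m:m\in J\rangle$ be distinct elements of $A$, with $J\subseteq\omega$ finite. Let $u\in\U$ and $k\geq-1$. Suppose we are given:
\begin{enumerate}
\item if $k\geq0$, a chart on the frames $\leq(k,J\cap k)$, whose licences hold of $\bar a$ and whose top label $\ell$ has $\psi_\ell(u,\theta\bar a)=0$;
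\item for each place $(i,\bar z)$ of level $>k$ in the variables $x,\bar y_J$, a value in $D_i$ whose error at $(u,\theta\bar a)$ is at most $\ep_i(1+2^{-h-1})$, where $h$ is the height.
\end{enumerate}
Then there is a valid extension $A\cup\{a\}$ by a new element, with $\theta a=u$, $I(a)=J$ and $f_m(a)=a_m$ for $m\in J$. The chart of $a$ extends the given chart and prescribes the given values.
\end{lemma}

\begin{proof}
All formulas are evaluated at $(u,\theta\bar a)$. If $k\geq0$, let $s_0=(k,J\cap k)$. By \ref{l:local}(b) for the top label, each given label has $\psi<t^+_{s_0}$. This bound is at most $t_s$ for every frame $s$ of level $>k$.

We choose labels at the frames $s=(l,J')$ with $l>k$ and $J'\subseteq J$ in the order of enumeration, so that each has $\psi=0$ and a true licence. At $s$, let $\tau$ list the labels below $s$, and let $c$ be given by (2). All these labels have $\psi\leq t_s$, so $(u,\theta\bar a)$ lies in the set $K$ of \ref{d:labels}. By \ref{l:local}(a) and \ref{o:licence}, a label as required exists.

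Give $a$ this chart and the stated pointers. Since the $a_m$ are distinct, different places of the same index give different tuples, and we give these the prescribed readings. Every label has $\psi\leq1$ and a true licence. So (V2) holds, and \ref{l:local}(b) gives (P2) for these tuples. Give all other new tuples accurate readings.
\end{proof}

Taking $J=\emptyset$ and $k=-1$, we can add an element without pointers at any position.

\section{Proof that the valid structures have a model completion}\label{s:qe}

\begin{defn}\label{d:T}
$T$ is the theory of valid structures together with the following axiom, for each frame $s=(l,J)$ and each chart $\sigma$ on the frames $\leq s$.
\begin{quote}
For all distinct $\bar y_J$ satisfying the licences of $\sigma$, there is $x\notin\bar y_J$ with the labels of $\sigma$, such that $f_m(x)=y_m$ for $m\in J$ and $f_m(x)=x$ for $m\in l\setminus J$.
\end{quote}
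\end{defn}

\begin{obs}\label{o:consistent}
Every valid structure embeds in a model of $T$.
\end{obs}

\begin{proof}
Suppose $\bar a$ satisfies the licences of $\sigma$. By \ref{l:local}(c) there is $u$ at which the formula of the top label vanishes. Apply Lemma \ref{l:point} with $k=l$ and accurate values, to obtain a valid extension containing a witness. Iterate, taking unions of chains.
\end{proof}

These axioms only produce elements which point to all of their parameters. The next lemma, which is the main step, shows that such elements suffice.

\begin{lemma}[Imitation]\label{l:imitate}
Let $B$ be valid, $b\in B$, and $N<\omega$. Let $C\subseteq B\setminus\{b\}$ be finite, with no element of $C$ pointing to $b$, and let $I=\{m:f_m(b)\in C\}$. Then there are a frame $(l,J)$ with $l\geq N$, a chart $\sigma$ on the frames $\leq(l,J)$, and an enumeration $\bar a=\langle a_m:m\in J\rangle$ of $C$ without repetition, such that:
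\begin{enumerate}
\item $I\subseteq J$, $a_m=f_m(b)$ for $m\in I$, and all members of $J\setminus I$ are at least $N$;
\item $\sigma$ agrees with the chart of $b$ on the frames $(l',J')$ with $l'\leq N$ and $J'\subseteq I$;
\item at places of index $i<N$, $\sigma$ prescribes the actual readings under $x\mapsto b$, $y_m\mapsto a_m$;
\item the licences of $\sigma$ hold of $\bar a$ in $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $k\geq\max\{N,|C|,1\}$ with $I\subseteq k$. Put $a_m=f_m(b)$ for $m\in I$. List the remaining elements of $C$ as $a_k,a_{k+1},\dots$, and let $J\subseteq 2k$ be the set of indices used. Note that $J\cap k=I$.

Let $\ell$ be the label of $b$ at $(k,I)$. By (V2) and \ref{l:local}(b), there is $u\in\U$ with
\[ d(u,\theta b)\leq\eta_k\qquad\text{and}\qquad\psi_\ell(u,\theta\bar a)=0. \]
We apply Lemma \ref{l:point} to $B$, $\bar a$, $u$ and the chart of $b$ on the frames $\leq(k,I)$. It remains to give values to the places of level $>k$. For places of index $i\geq N$, choose values accurate at $u$.

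Consider a place of level $>k$ and index $i<N$. Its height $h$ satisfies $k<h\leq2k$, so it involves some $a_m$ to which $b$ does not point. Also no element of $C$ points to $b$. Hence the corresponding tuple of $B$ has no apex, and its reading is accurate at $\theta b$. Give the place this value. By \ref{cont}(3), its error at $u$ is at most
\[ \ep_i+2^{-3k}\ \leq\ \ep_i(1+2^{-h-1}), \]
since $i\leq k-1$ and $h\leq 2k$.

So Lemma \ref{l:point} applies. Let $\sigma$ be the chart of the new element, restricted to the frames $\leq(2k,J)$. Clauses (1) and (2) are immediate. Clause (3) holds by (V1) for $b$ at levels $\leq k$, and by our choice at higher levels. Clause (4) holds because licences involve only readings of tuples from $C$, and these are the same in $B$ as in its extension.
\end{proof}

\begin{theorem}\label{t:qe}
Let $M\models T$ be $\kappa$-saturated, $\kappa>\aleph_0$. Let $A$ be a substructure of $M$, and let $B\supseteq A$ be valid with $|B|<\kappa$. Then $B$ embeds in $M$ over $A$. Consequently $T$ is complete and eliminates quantifiers.
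\end{theorem}

\begin{proof}
Call a true statement about $B$ a \emph{basic fact} if it has one of the forms:
\begin{itemize}
\item $f_m(b)=b'$;
\item $r_i(\bar b)=v$;
\item $b$ has the label $\ell$ at $(l,J)$, and $f_m(b)=b_m$ for each $m\in J$.
\end{itemize}
An injection of $B$ into a valid structure which preserves the basic facts is an embedding. So by saturation it suffices to prove the following. If $C^*\subseteq B$ is finite and $\Delta$ is a finite set of basic facts mentioning only elements of $C^*$, then there is an injection $g:C^*\to M$ which fixes $C^*\cap A$ and preserves $\Delta$.

We use induction on $|C^*\setminus A|$, for all $\Delta$ at once. The case $C^*\subseteq A$ is trivial. Otherwise, since there are no cycles and elements of $A$ point only into $A$, there is $b\in C^*\setminus A$ to which no element of $C^*$ points. Let $C=C^*\setminus\{b\}$. Let $N$ exceed all indices and levels occurring in $\Delta$, and take $(l,J)$, $\sigma$ and $\bar a$ from Lemma \ref{l:imitate}.

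The licences of $\sigma$ follow from finitely many readings of tuples from $C$. Add these to the facts in $\Delta$ which do not mention $b$. No new elements are involved, so the inductive hypothesis gives an injection $g:C\to M$, fixing $C\cap A$, which preserves all of them. Now $g(\bar a)$ satisfies the hypothesis of the axiom for $\sigma$. Let $g(b)$ be a witness. It is not in $g(C)$, and \ref{l:imitate}(1)--(3) show that the facts in $\Delta$ which mention $b$ are preserved.

The last sentence of the theorem follows by the usual embedding test. Note that $T$ is consistent by \ref{o:consistent}, and that $A$ may be empty.
\end{proof}

\section{Forking in the cover}\label{s:forking}

Let $\C$ be the monster model of $T$, and let $\theta$ be a position map for it. By \ref{l:point} and \ref{t:qe}, every $T_0$-type over a small subset of $\theta(\C)$ is realized in $\theta(\C)$. So $\theta(\C)$ is metrically complete and is a saturated model of $T_0$. From now on we take $\U=\theta(\C)$. Since the readings determine types continuously, $(T,\theta)$ is a cover of $T_0$.

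The functions of $L$ are unary, so $\gen{A\cup B}=\gen A\cup\gen B$. By quantifier elimination, isomorphisms between small substructures of $\C$ are elementary.

\begin{obs}\label{o:realize}
Let $A\subseteq\C$ be a small substructure. Let $B\supseteq A$ be small and valid, with a position map $\theta':B\to\U$ which agrees with $\theta$ on $A$. Then there is an embedding $g:B\to\C$ over $A$ with $\theta\circ g=\theta'$. We may require that $g(B\setminus A)$ avoid any given small set.
\end{obs}

\begin{proof}
Let $A'\supseteq A$ be a small substructure of $\C$ containing the given set and a preimage of each point of $\theta'(B)$. Renaming elements of $B$, assume $B\cap A'=A$. Form a free union of $A'$ and $B$ and embed it over $A'$. The embedding preserves distance zero between positions.
\end{proof}

\begin{claim}\label{c:transparent}
The cover is transparent.
\end{claim}

\begin{proof}
Any small subset of $\U$ is $\theta(A)$ for a set $A$ of elements without pointers, and such an $A$ is a substructure. Suppose $\bar u$ and $\bar u'$ have the same type over $\theta(A)$. By \ref{l:point} there is a valid extension $A\cup\bar b$ by distinct new elements with positions $\bar u$. Sending $\bar b$ to $\bar u'$ instead gives another position map for the same structure. Realize both by \ref{o:realize}. The two images of $\bar b$ are conjugate over $A$, so $\bar u$ and $\bar u'$ are too.
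\end{proof}

\begin{theorem}\label{t:simple}
Suppose $T_0$ is simple. Then $T$ is simple, and $A$ is independent from $B$ over $C$ if and only if
\begin{enumerate}
\item[(i)] $\gen A\cap\gen B\subseteq\gen C$, and
\item[(ii)] $\theta\gen A$ is independent from $\theta\gen B$ over $\theta\gen C$ in $\U$.
\end{enumerate}
\end{theorem}

\begin{proof}
We verify the hypotheses of Fact \ref{f:kp} for the relation given by (i) and (ii), using Fact \ref{f:by}.

Automorphisms of $\C$ induce automorphisms of $\U$, which gives invariance. Symmetry, full transitivity and finite character hold for each of (i) and (ii), since generation commutes with unions.

For local character, let $\bar a$ be finite, so that $\gen{\bar a}$ is countable. Given $B$, some countable $C\subseteq B$ has $\gen{\bar a}\cap\gen B\subseteq\gen C$. By local character in $\U$, we may enlarge $C$ within $B$ by a set of bounded size so that (ii) holds.

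For extension, let $C\subseteq B$. Choose a realization of the type of $\theta\gen{AC}$ over $\theta\gen C$ which is independent from $\theta\gen B$. It is a position map for $\gen{AC}$. Apply \ref{o:realize} over $\gen C$, avoiding $\gen B$.

It remains to prove the independence theorem. Let $M\preceq\C$ be small. Let $A,B\supseteq M$ be substructures, independent over $M$. Let $C_1,C_2\supseteq M$ be substructures, isomorphic over $M$, with $C_1$ independent from $A$ and $C_2$ independent from $B$ over $M$.

Take an abstract copy $C$ of $C_1$ and $C_2$ over $M$, meeting $A\cup B$ in $M$. By (i), we may copy the structure of $C_1\cup A$ onto $C\cup A$, and that of $C_2\cup B$ onto $C\cup B$. The three valid structures
\[ A\cup B,\qquad C\cup A,\qquad C\cup B \]
intersect pairwise in the common substructures $A$, $B$ and $C$.

A condition $\vp(\theta x,\theta\bar m)<r$, with $\bar m\in M$, is open in the Stone space of $T$. So if it has a solution in $\C$, it has one in $M$. By the Tarski--Vaught test, $\theta(M)$ is dense in an elementary submodel of $\U$.

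The independence theorem in $\U$ now gives $\theta':C\to\U$ such that $\theta'(C)$ has the type of $\theta(C_1)$ over $\theta(A)$, has the type of $\theta(C_2)$ over $\theta(B)$, and is independent from $\theta(A\cup B)$ over $\theta(M)$. Together with $\theta$, this is a position map for each of the three structures. By Lemma \ref{l:union} they have a valid union. Embed it over $A\cup B$ by \ref{o:realize}. The image of $C$ has the two required types, and satisfies (i) and (ii) with $A\cup B$ over $M$.
\end{proof}

\begin{theorem}\label{t:nsop}
For each $n\geq3$, $T$ is $NSOP_n$ if and only if $T_0$ is.
\end{theorem}

\begin{proof}
Suppose $T$ is $NSOP_n$, and take an indiscernible sequence in $\U$. Lift it to $\C$ and extract an indiscernible sequence. The projection of the new sequence has the same type as the original, so a cycle in $\C$ projects to the required cycle in $\U$.

Conversely, let $\langle A_j:j<\omega\rangle$ be indiscernible in $\C$. We may assume that the $A_j$ enumerate substructures. By indiscernibility, any two of them intersect in the same substructure $R$, on which the enumerations agree. Take $n$ copies $A'_j$, $j\in\mathbb Z/n$, disjoint over $R$, and give each $A'_j\cup A'_{j+1}$ the structure of $A_0\cup A_1$. As $n\geq3$, two different pieces intersect in $R$ or in a single $A'_j$.

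If $T_0$ is $NSOP_n$, there is an $n$-cycle for the sequence $\langle\theta A_j:j<\omega\rangle$. This is a common position map for the pieces. Apply \ref{l:union} and \ref{t:qe}.
\end{proof}

\section{The characterization of transparent sorts}\label{s:main}

\begin{theorem}\label{t:main}
Let $T_0$ be a complete continuous theory in a countable language.
\begin{enumerate}
\item $T_0$ has a transparent cover if and only if it is dictionaric.
\item $T_0$ has a simple transparent cover if and only if it is dictionaric and simple.
\item For $n\geq3$, $T_0$ has an $NSOP_n$ transparent cover if and only if it is dictionaric and $NSOP_n$.
\end{enumerate}
\end{theorem}

\begin{proof}
The implications from right to left are \ref{c:transparent}, \ref{t:simple} and \ref{t:nsop}. For the converses, let $(T,\theta)$ be any transparent cover.

Let $B\subseteq\U$ be small, and let $A$ be given by transparency. Let $K\subseteq U\subseteq S_n(B)$, with $K$ closed and $U$ open. The map $\pi:S^T_n(A)\to S_n(B)$ induced by $\theta$ is a continuous surjection. Choose a formula $\chi$ of $T$ over $A$ between $\pi^{-1}(K)$ and $\pi^{-1}(U)$, and put $X=\theta(\chi(\C))$. Then $K\subseteq X\subseteq U$.

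The function $d(\theta\bar x,\theta\bar y)$ is a uniform limit of definable functions with finite range. Hence so is
\[ \dist(\theta\bar x,X)=\inf\{d(\theta\bar x,\theta\bar y):\chi(\bar y)\}, \]
which is therefore continuous on $S^T_n(A)$. Since $X$ is invariant under $\operatorname{Aut}(\C/A)$, transparency makes this function constant on the fibers of $\pi$. As $\pi$ is a quotient map, $\dist(\cdot,X)$ is a formula of $T_0$ over $B$. By saturation its zero set is $X$. So $X$ is definable over $B$, and $T_0$ is dictionaric.

If $T_0$ is not simple, lift the parameters in Fact \ref{f:by} to $\C$. Any formula of $T$ between the conditions $\vp=0$ and $\vp<\ep$ then has the tree property. Finally, the first paragraph of the proof of \ref{t:nsop} applies to any cover.
\end{proof}

To apply the theorem we recall Hanson's observation that small theories are dictionaric, with its short proof.

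\begin{fact}[Hanson \cite{H1}]\label{f:small}
If $S_1(\bar v)$ is separable in the $d$-metric for every finite $\bar v$, then $T_0$ is dictionaric.
\end{fact}

\begin{proof}
Given $K\subseteq U$ with $K$ nonempty, take a formula $\vp$ over $\bar v$ which is $0$ on $K$ and $1$ off $U$. Fix a countable base for the metric topology. Choose $r\in(0,1)$ which is not the infimum of $\vp$ on any basic set. Then $X=\{\vp\leq r\}$ is the metric closure of $\{\vp<r\}$. Distance to a closed set is lower semicontinuous, and distance to an open set is upper semicontinuous. So $\dist(x,X)$ is continuous.
\end{proof}

\begin{concl}\label{c:wstable}
Every $\omega$-stable continuous theory has a simple transparent cover. More generally, so does every simple continuous theory satisfying the hypothesis of \ref{f:small}. Disjoint sets of pointer-free elements of the cover are independent over a third such set exactly when their positions are independent in the sense of $T_0$.
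\end{concl}

\begin{disc}
This applies to Hilbert spaces, atomless probability algebras, atomless $L^p$ lattices, and compact structures. Some hypothesis beyond stability is needed. An infinite set with the discrete metric and a unary predicate taking every value in $[0,1]$ is superstable. It is not dictionaric, so it has no transparent cover at all.

The sorts so obtained are in general not eliminable. For example, take $T_0$ to be the theory of Hilbert spaces, and let $p$ be a complete type of $T$ whose realizations have unit vectors as positions. A relatively definable equivalence relation on $p$ which is coarser than equality of positions induces, by transparency, a clopen set of types of pairs of unit vectors. That type space is the interval $[-1,1]$, so the relation has only one class.
\end{disc}

\section{Ultrapowers of the cover}\label{s:ultra}

\begin{cont}
$T_0$ is dictionaric, and $T$ is the theory of \ref{d:T}. $M\models T$ is $\aleph_1$-saturated, so $M_0=\theta(M)$ is a model of $T_0$. $\de$ is a regular ultrafilter on $\lambda$.

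We say $\de$ is \emph{good for} a theory if its ultrapowers of models of that theory are $\lambda^+$-saturated. This does not depend on the model chosen; for continuous logic see \cite{K}. $\de$ is \emph{flexible} \cite{M2} if for each nonstandard $k\in\omega^\lambda/\de$ there are $X_\alpha\in\de$, $\alpha<\lambda$, such that each $t<\lambda$ lies in at most $k(t)$ of them.
\end{cont}

\begin{fact}\label{f:uf}
\begin{enumerate}
\item \emph{(Malliaris \cite{M1})} A regular ultrapower of a model in a countable language is $\lambda^+$-saturated if it realizes all $\vp$-types over sets of size at most $\lambda$, for each formula $\vp$.
\item \emph{(Shelah \cite[VI.4.8]{Sh})} If $\de$ is good for an unstable theory, then any $\lambda$ nonstandard elements of $\omega^\lambda/\de$ have a nonstandard lower bound.
\item \emph{(\cite{M2}, \cite{MS2})} If $\de$ is good for a theory which is not simple, or is simple but not low, then $\de$ is flexible and good for the random graph.
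\end{enumerate}
\end{fact}

Note also that if $\de$ is good for the random graph, then disjoint sets of size at most $\lambda$ in an ultrapower of an infinite set are separated by an internal set. To see this, put a model of the random graph on the set.

\begin{theorem}\label{t:ultra}
If $\de$ is good for $T$, it is good for $T_0$. The converse holds when $\de$ is flexible and good for the random graph.
\end{theorem}

\begin{proof}
Let $N=M^\lambda/\de\preceq\C$. Each $\vp\circ\theta$ is a uniform limit of definable functions with finite range. So $\theta(N)$ is the metric ultrapower of $M_0$. A $T_0$-type over $\theta(A)$ lifts to a partial type over $A$, which proves the first statement.

For the converse, let $A\subseteq N$ be a substructure of size at most $\lambda$, let $\bar b$ be a finite tuple from $\C$, and fix a formula $\vp$ of $T$. By \ref{f:uf}(1) it suffices to realize the $\vp$-type of $\bar b$ over $A$.

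Let $B=\gen{\bar b}$ and $A_0=B\cap A$. Regard the elements of the countable set $B$ as variables, and let $\langle\chi_n:n<\omega\rangle$ be increasingly strong formulas generating the diagram of $B$. By quantifier elimination there are a finite set $\bar x\subseteq B\setminus A_0$ and $i_*<\omega$ such that the $\vp$-type follows from:
\begin{itemize}
\item the formulas $\chi_n$, with the variables in $A_0$ interpreted as themselves;
\item the inequalities $x\neq c$, for $x\in\bar x$ and $c\in A$;
\item the actual readings of index $<i_*$ on tuples from $\bar x\cup A$ which meet both $\bar x$ and $A\setminus A_0$.
\end{itemize}
The tuples in the last item have no apex, so their readings are accurate.

A \emph{request} is a statement $r_i(\bar z)=v$ with $i<i_*$, where $\bar z$ consists of variables from $\bar x$ and parameters from $\C$, with at least one variable and with one parameter marked. Two requests \emph{conflict} if they have the same $i$ and $\bar z$ but different $v$. Given $e:B\to\C$, a request is \emph{$n$-good for $e$} if its marked parameter differs from the images under $e$ of the first $n$ elements of $A_0$, and its error under $e$ is at most $\ep_i+2^{-n}$.

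\begin{claim}\label{c:requests}
For each $k$ there is $n(k)$ with the following property. Suppose $e$ satisfies $\chi_{n(k)}$, $R$ is a set of at most $k$ requests which are $n(k)$-good for $e$ and have no conflicts, and $W\subseteq\C$ has size at most $k$. Then some $e'$, agreeing with $e$ on $A_0$, satisfies $\chi_k$ and $R$, and sends $\bar x$ outside $W$.
\end{claim}

\noindent\emph{Proof.}
Apart from its parameters, $R$ has only finitely many possible forms. The hypotheses are closed conditions, and the conclusion is first order. So if the claim fails, saturation gives a counterexample in which $e$ is an embedding and the requests are $n$-good for every $n$.

Let $A^*$ be generated by $e(B)$, $W$ and the parameters of $R$. Take a new copy $B'$ of $e(B)$ over $e(A_0)$, meeting $A^*$ in $e(A_0)$, with the same positions as $e(B)$. Each requested tuple lies in neither $A^*$ nor $B'$, and its requested value is accurate. By \ref{l:union} there is a valid union satisfying $R$. Embedding it over $A^*$ gives $e'$, a contradiction. \hfill\emph{Claim \ref{c:requests}} $\square$

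\medskip
By hypothesis, the type of $\theta(B)$ over $\theta(A)$ is realized in $\theta(N)$. By \ref{o:realize} and the $\aleph_1$-saturation of $N$, there is an embedding $e:B\to N$ over $A_0$ with these positions.

List the readings to be realized as requests $\rho_\alpha$, $\alpha<\lambda$, marking in each a parameter outside $A_0$. (If there are none, omit them below.) List $A$ as $\{c_\alpha:\alpha<\lambda\}$. Fix representatives in $M^\lambda$, and write $e[t]$, $\rho_\alpha[t]$, $c_\alpha[t]$ for the coordinates at $t$.

Each $\rho_\alpha$ is $n$-good for $e$ for every $n$. By \L o\'s's theorem and \ref{f:uf}(2), there is a nonstandard $n_*$ such that $e[t]$ satisfies $\chi_{n_*(t)}$ for almost all $t$, and for each $\alpha$, the request $\rho_\alpha[t]$ is $n_*(t)$-good for $e[t]$ for almost all $t$. Choose a nonstandard $k_*$ with $n(k_*(t))\leq n_*(t)$ for almost all $t$.

Fix $i$ and an arrangement of variables in $\bar z$. Requests of this form with different values have different tuples of parameters. So there is a finite internal partition of the relevant power of $N$ which separates these tuples according to the value requested.

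By flexibility, we may now choose $X_\alpha\in\de$ such that:
\begin{itemize}
\item each $t$ lies in at most $k_*(t)$ of the $X_\alpha$;
\item for $t\in X_\alpha$, the request $\rho_\alpha[t]$ is $n_*(t)$-good for $e[t]$;
\item for $t\in X_\alpha$, the parameters of $\rho_\alpha[t]$ lie in the correct piece of the partition at $t$.
\end{itemize}
For almost all $t$, Claim \ref{c:requests} applies to $e[t]$, $R=\{\rho_\alpha[t]:t\in X_\alpha\}$ and $W=\{c_\alpha[t]:t\in X_\alpha\}$. Its conclusion involves finitely many variables, so we may take $e'[t]$ in $M$. The resulting map $e':B\to N$ fixes $A_0$ and satisfies every $\chi_n$, every inequality and every request.
\end{proof}

\begin{concl}\label{c:keisler}
Let $T_0$ be a dictionaric continuous theory. Suppose $T_0$ lies, in Keisler's order, above some first order theory which is non-simple or non-low. Then $T_0$ is Keisler-equivalent to the first order theory $T$, which is simple if $T_0$ is.
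\end{concl}

\begin{proof}
By \ref{f:uf}(3), every regular ultrafilter which is good for $T_0$ is flexible and good for the random graph. Apply Theorem \ref{t:ultra}.
\end{proof}

At the other extreme, every regular ultrafilter is good for Hilbert spaces, since the ultrapowers have dimension greater than $\lambda$. So their cover lies below every non-low theory. Thus the complexity studied here is already present at the bottom of the region for which \cite{MS} needs a large cardinal.

\section{Some further questions}\label{s:q}

Theorem \ref{t:main} concerns covers which induce no new structure. Without this requirement the obstruction may disappear.

\begin{qst}
Does every simple continuous theory have a simple cover? It would suffice to show that every simple continuous theory has a simple dictionaric expansion.
\end{qst}

An element of our cover may point to infinitely many independent elements, and the number of exceptions it is allowed grows as the exceptions become smaller. It is natural to ask whether both features are necessary.

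\begin{qst}
Does every low simple theory eliminate hyperimaginaries? Does every simple theory in which all finite tuples have finite weight?
\end{qst}

Finally, flexibility was essential in the proof of Theorem \ref{t:ultra}.

\begin{qst}
Is every dictionaric continuous theory Keisler-equivalent to a first order theory?
\end{qst}

\end{document}
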